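\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\nc}{\newcommand}
\nc{\on}{\operatorname}
\nc{\C}{\mathbf C}\nc{\R}{\mathbf R}\nc{\bP}{\mathbf P}
\nc{\cA}{\mathcal A}\nc{\cB}{\mathcal B}\nc{\cC}{\mathcal C}
\nc{\cE}{\mathcal E}\nc{\cG}{\mathcal G}\nc{\cH}{\mathcal H}
\nc{\cM}{\mathcal M}\nc{\cO}{\mathcal O}
\nc{\fa}{\mathfrak a}\nc{\fc}{\mathfrak c}\nc{\fg}{\mathfrak g}
\nc{\VV}{\mathbb V}\nc{\LL}{\mathbb L}\nc{\one}{\mathbf 1}
\nc{\La}{\mathcal La}\nc{\St}{\mathcal St}\nc{\wt}{\widetilde}
\nc{\Hom}{\on{Hom}}\nc{\End}{\on{End}}\nc{\Av}{\on{Av}}
\nc{\QC}{\on{QCoh}}\nc{\Coh}{\on{Coh}}\nc{\IC}{\on{IndCoh}}
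\nc{\Perf}{\on{Perf}}\nc{\Bun}{\on{Bun}}\nc{\Rep}{\on{Rep}}
\nc{\Spec}{\on{Spec}}\nc{\cone}{\on{cone}}\nc{\quot}{/\!\!/}

\title{Langlands Duality on the Twistor Line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the tamely ramified geometric Langlands equivalence for the twistor line, which Ben-Zvi and Nadler conjectured as a geometric form of the local Langlands correspondence for real groups. For every inner class of real reductive groups, monodromic sheaves on the moduli of real parabolic bundles are equivalent to ind-coherent sheaves on the Langlands parameter stack, as modules over the affine Hecke category. The equivalence holds for all monodromies at once. In particular, the equivariant sheaves which realize representations of real groups embed fully faithfully into sheaves on Langlands parameters.
\end{abstract}

\maketitle
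\tableofcontents

\section{Introduction}

In \cite{BN}, Ben-Zvi and Nadler showed that the unipotent loop spaces of the Adams--Barbasch--Vogan parameter spaces fit together into one stack, the moduli of local systems on a M\"obius strip with a flag along the boundary. They expected this stack to be the spectral side of a geometric Langlands correspondence whose automorphic side contains the representation theory of real groups. The conjecture goes back to \cite{BN07} and is discussed in \cite[\S4]{BCHN}. In this paper we construct the conjectured equivalence.

Section~\ref{s:back} collects background on Hecke categories and twisted conjugation. Section~\ref{s:aut} studies the automorphic category as a Hecke module. Section~\ref{s:whit} computes its Whittaker category, and Section~\ref{s:main} deduces the main theorem.

\medskip\noindent{\em Categorical conventions.}
Categories are stable $\C$-linear $\infty$-categories, functors are derived, and $\Hom$ is a complex. Sheaves on real analytic stacks are taken in the classical topology, with no finiteness condition on stalks. Generation allows direct summands.

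\medskip\noindent{\em Lie notation.}
Let $G^\vee$ be a connected quasi-split real reductive group, with real Borel subgroup $B^\vee=T^\vee N^\vee$. Let $G\supset B\supset T$ be the complex dual group. Put $\Lambda=X^*(T)=X_*(T^\vee)$ and $R=\C[\Lambda]$. Let $\delta$ be the Galois involution of $\Lambda$, $W$ the Weyl group, and $\wt W$ the extended affine Weyl group. Roots $\alpha\in\Lambda$ are roots of $G$, so that the $\alpha^\vee$ are the roots of $G^\vee$. We take $B$ to be the negative Borel, so that $\cO(\lambda)$ is globally generated for dominant $\lambda$.

Complex conjugation of the affine Grassmannian of $G^\vee$ gives a tensor involution of the Satake category which commutes with cohomology. It thus defines an involution $\eta$ of $G$, which preserves $B$ and $T$ and acts on $\Lambda$ by $\delta$.

\subsection{The twistor line}

The twistor line is $\bP^1$ with the real structure $\sigma(t)=-1/\bar t$. It has no real points.

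\begin{defn}
Let $\Bun$ be the real analytic stack of real $G^\vee$-bundles on the twistor line with a reduction to $N^\vee$ of the fiber at $0$. The {\em automorphic category} $\cM$ consists of sheaves on $\Bun$ which are locally constant along the orbits of $T^\vee(\C)$.
\end{defn}

\begin{defn}[\cite{BN}]
The {\em Langlands parameter variety} is
$$\La^\eta=\{(g,B')\in G\times G/B\mid g\eta(g)\in B'\},$$
with $G$ acting by twisted conjugation.
\end{defn}

The universal monodromic affine Hecke category $\cH$ acts on $\cM$ by modifications at $0$. By the theorem of Bezrukavnikov \cite{Be}, as extended by Dhillon and Taylor \cite{DT1,DT2}, $\cH$ is the category of ind-coherent sheaves on the Steinberg stack. Hence it also acts on $\IC(\La^\eta/G)$.

\begin{thm}\label{main}
For every $G^\vee$, there is an equivalence of $\cH$-module categories
$$\cM\simeq\IC(\La^\eta/G).$$
It takes the universal local system on the real flag manifold of the trivial bundle, extended by zero and suitably shifted, to the structure sheaf of the component $\{g\,\eta(B')g^{-1}=B'\}$.
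\end{thm}

\begin{remark}
Ben-Zvi and Nadler also predict that the equivalence respects the circle actions on the two sides. We do not address this compatibility.
\end{remark}

\subsection{Real groups}

For $t\in T$, let $\cM_t\subset\cM$ be the subcategory of generalized monodromy $t$. Let $\La^\eta_t$ be the formal neighborhood of the locus where the ordered eigenvalues of $g\eta(g)$ equal $t$. In \cite{BN}, $\La^\eta_t/G$ is identified with the unipotent loop space of the Adams--Barbasch--Vogan parameter space.

\begin{corollary}\label{cor}
\begin{enumerate}
\item For every $t\in T$, we have $\cM_t\simeq\IC(\La^\eta_t/G)$.
\item Let $G_\R$ be the automorphism group of a semistable real $G^\vee$-bundle, for example any pure inner form of $G^\vee$. The category of monodromic sheaves on $G_\R\backslash G^\vee/N^\vee$ embeds fully faithfully into $\IC(\La^\eta/G)$. The embedding takes compact objects to coherent complexes, and commutes with monodromy and with the finite Hecke category.
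\end{enumerate}
\end{corollary}

The sheaves in (2) are those from which Kashiwara and Schmid \cite{KSd} construct the admissible representations of $G_\R$. The monodromy is the exponential of the infinitesimal character, up to the usual shift. Thus (2) is a categorical local Langlands correspondence in which the infinitesimal character varies in an algebraic family.

\subsection{Earlier work and method}

For a complex group regarded as a real group, Theorem~\ref{main} amounts to the theorem of \cite{Be,DT2}, which we use as an input. Beyond that case, the closest results known to us are due to Chen. In \cite{C1} he obtains a version of Bezrukavnikov's equivalence for quasi-split symmetric spaces. In \cite{C2} he formulates an unramified version of the conjecture, constructs its spectral action, and establishes instances for quasi-split blocks and for $U(p,q)$, $GL_1(\mathbf H)$ and $GL_2(\R)$. The strata of $\Bun$ were studied by Chen and Yi \cite{CY}.

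Following the pattern of \cite{Be,DT2}, we first compute a Whittaker category and then recover the whole category from it. Each step needs a new argument for real groups.

For the first step, we do not know in advance that central sheaves produce tilting objects. We use a depth argument instead, based on the tilting bundles of Bezrukavnikov--Mirkovi\'c \cite{BM} and Van den Bergh \cite{VdB}. The accompanying computation of intertwining operators is a relative of the endomorphism theorems of \cite{BV,IY}. Reduction to codimension one is an idea of Soergel which is also used in \cite{IY,DT1}.

For the second step, we need a uniform bound on the amplitude of Hecke functors. This is a real analogue of Lusztig's boundedness theorem \cite{Lu}. It holds because compact and noncompact affine roots alternate on the twistor line.

\section{Hecke categories and twisted conjugation}\label{s:back}

\subsection{The affine Hecke category}

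Let $I^+$ be the pro-unipotent radical of the Iwahori subgroup. The category $\cH$ consists of sheaves on $I^+\backslash G^\vee((t))/I^+$ which are locally constant on Iwahori double cosets. For $w\in\wt W$, let $\Delta_w$ and $\nabla_w$ be the perverse $!$- and $*$-extensions of the universal local system. Both families are multiplicative when lengths add. The $\Delta_w$ are compact generators with inverses $\nabla_{w^{-1}}$, so $\cH$ is rigid. For a simple affine reflection $s$ with root $\alpha$, there is a triangle
\begin{equation}\label{kappa}
\Delta_s\xrightarrow{\ \kappa\ }\nabla_s\longrightarrow\cone(1-e^\alpha:\one\to\one).
\end{equation}

Put $\cG=G/G$, $X=B/B$ and $\St=X\times_\cG X$.

\begin{thm}[\cite{DT1,DT2,Ta}]\label{DT}
There is a monoidal equivalence $\cH\simeq\IC(\St)$ with the following properties.
\begin{enumerate}
\item The diagonal functor $\QC(X)\to\cH$ sends $\cO(\lambda)$ to an object $J_\lambda$, equal to $\nabla_{t^\lambda}$ for dominant $\lambda$. The ring $R=\cO(X)$ acts by monodromy.
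\item The functor $\Rep G\to\QC(\cG)\to\cH$, with its central structure and tautological automorphism, is Gaitsgory's nearby cycles functor \cite{Ga}, with its central structure and monodromy.
\item The object $\Xi=\cO_\St$ is the big tilting sheaf. It is filtered by the $\Delta_w$, $w\in W$, each occurring once.
\item For $h$ supported on $G^\vee$, put $\VV(h)=\Hom(\Xi,h)$. In the right module $\QC(X)$ we have $\cO_X*h\simeq\cO_X\otimes_R\VV(h)$. The bimodule $\VV(\Delta_w)$ is the ring of functions on the graph of $w$. If $G=G'/A$ with $A$ finite central and $G'$ having simply connected derived group, then $\VV(\Xi)=\cO(T'\times_{T'/W}T')^A$.
\end{enumerate}
\end{thm}

Properties (2) and (4) are built into the construction: the equivalence comes from the action of $\cH$ on the Whittaker module $\QC(X)$, which is defined using $\VV$, and on which $\QC(\cG)$ acts through Gaitsgory's functor.

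\subsection{The twisted Grothendieck--Springer map}

Let $G\eta$ be the nonidentity component of $G\rtimes\langle\eta\rangle$. Put
$$Y=G\eta/G,\qquad \wt Y=B\eta/B,\qquad Z=Y\times_\cG X,$$
where $Y\to\cG$ is the squaring map. The stack $Z$ is $\La^\eta/G$; it is underived by the dimension count in Section~\ref{s:gen}. Let $\pi:\wt Y\to Y$ be the natural proper map.

The ring $R_0=\cO(T\eta)^T$ is spanned by the characters in $\Lambda^\delta$. The twisted Chevalley theorem gives $\fc:=G\eta\quot G=\Spec R_0^{W^\delta}$, and this is finite over $G\quot G$.

The Coxeter generators $s$ of $W^\delta$ are the longest elements for the Levi subgroups $L$ attached to $\delta$-orbits $\{\alpha,\delta\alpha\}$ of simple roots. Put $d_s(y)=\det(1-\on{Ad}y\,|\,\mathfrak n_L)\in R_0$. According to the type of $L$, and up to units,
\begin{equation}\label{ds}
A_1:\ d_s=1\pm e^\alpha,\qquad A_1\times A_1:\ d_s=1-\alpha(y^2),\qquad A_2:\ d_s=1-\alpha(y^2)^2.
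\end{equation}

By {\em completion} at a point of $\fc$ we mean base change to its completed local ring. The following is the Jordan decomposition of \cite{BN} in our setting.

\begin{lemma}\label{jordan}
Let $y\in T\eta$ have centralizer $G_y$. The completion of $Y$ at $y$ is the completion of $\fg_y/G_y$ at $0$. The pullback of $\pi$ to $\fg_y/G_y^\circ$ is a disjoint union of Grothendieck--Springer maps for $G_y^\circ$, one for each $G_y^\circ$-orbit of Borel subgroups normalized by $y$.
\end{lemma}

\begin{proof}
Apply Luna's theorem to the slice $y\exp(\xi)$. On the completion, a Borel subgroup is normalized by $y\exp(\xi)$ exactly when it is normalized by $y$ and by $\xi$. The fixed locus of $y$ on $G/B$ is a disjoint union of flag varieties of $G_y^\circ$ \cite{St}.
\end{proof}

Thus $\pi_*\cO$ is a vector bundle in degree zero, with $\cO_Y$ as a summand. Both $Y$ and $\wt Y$ have trivial canonical bundle, so $\pi_*$ commutes with duality. Let
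$$\wt Y\xrightarrow{\ \pi'\ }Y'\xrightarrow{\ q\ }Y$$
be the Stein factorization. The group $W^\delta$ acts on $Y'$, and generically over $\fc$ we have $Y'=Y\times_\fc\Spec R_0$. Where $G_y^\circ$ is a torus, $\pi'$ is an isomorphism and $q$ is a $W^\delta$-torsor. Over points of $\fc$ of codimension at most one, the fibers of $\pi$ have dimension at most one.

Let $\Lambda^+$ be the set of $\lambda$ for which $\lambda+\delta\lambda$ is dominant.

\begin{lemma}\label{spec}
\begin{enumerate}
\item The algebra $\cB=\mathcal End_Y(\pi_*\cO)$ is contained in the algebra of operators generated by $\cO_{Y'}$, $W^\delta$ and the $d_s^{-1}(1-s)$.
\item After completion at any closed point of $\fc$, $\Perf(\wt Y)$ is generated by vector bundles whose direct images are vector bundles.
\item The objects $\pi_*\cO(\lambda)$, $\lambda\in\Lambda^+$, generate $\Perf(Y)$.
\item We have $R\Gamma(\wt Y,\cO)=R_0$. If $\lambda\in(1-\delta)\Lambda$ then $\cO(\lambda)\simeq\cO$. For all other $\lambda\in\Lambda^+$, $R\Gamma(\wt Y,\cO(\lambda))=0$.
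\end{enumerate}
\end{lemma}

\begin{proof}
We check (1)--(3) in the local model of Lemma~\ref{jordan}.

(1) The group $W^\delta$ permutes the components transitively. On each component the endomorphisms form the nil-Hecke algebra of $G_y^\circ$, which is generated by functions and divided differences. Each root of $G_y^\circ$ is, up to a local unit, a $W^\delta$-conjugate of some $d_s$.

(2) By \cite[Theorem 1.5.1, \S2.5]{BM}, the Grothendieck--Springer variety of a simply connected group has an equivariant vector bundle $\mathcal T$ which generates its derived category, has no higher self-extensions, and contains $\cO$ as a summand. So $\mathcal T$ and $\mathcal T^\vee$ have no higher cohomology, and by duality the direct image of $\mathcal T$ is a vector bundle. Tensor $\mathcal T$ with representations of a finite cover of $G_y^\circ$, take invariants under the kernel of the cover, and induce to $G_y$.

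(3) For $G_y^\circ$, the direct images of all the $\cO(\mu)$ generate. The following standard argument shows that dominant $\mu$ suffice. Suppose $\langle\mu,\alpha^\vee\rangle=-n<0$ for a simple root $\alpha$, with minimal parabolic $P$. On a finite cover, choose an irreducible $P$-module $U$ and a weight $\nu$ with $\langle\nu,\alpha^\vee\rangle=-1$, such that $U\otimes\nu$ has weights $\mu,\dots,\mu+(n-1)\alpha$. The resolution $\cO_{\mathfrak p}(-\alpha)\to\cO_{\mathfrak p}$ of $\cO_{\mathfrak b}$ and the Borel--Weil--Bott theorem show that $\cO(\nu)$ and $\cO(\nu+\alpha)$ have isomorphic direct images on $\mathfrak p/P$. After tensoring with $U$, this expresses the direct image of $\cO(\mu)$ through those of $\cO(\mu+j\alpha)$, $1\le j\le n$. Now induct on the norm of $\mu$, and then on its distance from the dominant chamber.

Given a dominant $\mu$, choose a $\delta$-stable chamber for $G$ whose closure contains $\mu$ and which induces the dominant chamber of $G_y^\circ$. Push $\cO(\mu)$ forward from the corresponding component to $\wt Y$. The result is the sum of the line bundles given by the characters of $T^\delta$ which extend $\mu$, and these are restrictions of elements of $\Lambda^+$.

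(4) The $T$-weights of $\cO(T\eta)$ form $(1-\delta)\Lambda$, and are weights of units. Those of $\bigwedge\mathfrak n^*\otimes\cO(N)$ are sums of positive roots. Pair with the sum of the positive coroots.
\end{proof}

\section{Real bundles as a Hecke module}\label{s:aut}

\subsection{Strata}

A {\em stratum} is an isomorphism class $\gamma$ of real bundles $E$ with a Borel reduction at $0$, or its preimage in $\Bun$. Each quasi-compact open substack contains finitely many strata. By the Birkhoff decomposition, the automorphism group of $\gamma$ is a connected solvable real algebraic group, and evaluation at $0$ identifies a real maximal torus $T_\gamma$ with a real form of $T^\vee$. Let $\tau\in W\delta$ be its Galois involution on $\Lambda$, and put $r(\gamma)=\on{rk}\Lambda^\tau$.

The stratum is homotopy equivalent to $T^\vee(\C)/T_\gamma(\R)$. Its local systems are therefore modules over $R_\gamma=\C[\Lambda^\tau]$, and the monodromy map $R\to R_\gamma$ is induced by $1+\tau$.

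The torus $T_\gamma$ splits off root line bundles from $\on{ad}E$. An affine root $a=\alpha^\vee+n$ determines, up to a scalar, a section $e_a$ of the corresponding line bundle which is invertible on $\C^\times$ and has order $n$ at $0$. Conjugation sends $e_a$ to a multiple of some $e_{\sigma a}$. If the reduction of $E$ to $T_\gamma$ has degree $\mu$, then
$$\sigma a=-a\circ\theta_\gamma,\qquad \theta_\gamma(v)=-\tau v-\mu\quad(v\in\Lambda_\R).$$
Let $\fa$ be the fundamental alcove, and let $\ell(\gamma)$ be the number of walls separating $\fa$ from $\theta_\gamma\fa$.

We call $a$ {\em real} if $\sigma a=a$, {\em imaginary} if $\sigma a=-a$, and {\em complex} otherwise. An imaginary root is {\em compact} or {\em noncompact} according to the real form of $\mathfrak{sl}_2$ generated by $e_{\pm a}$. This is decided by the sign of the Killing pairing of $e_a$ with its conjugate. The product of the function $t$ with its conjugate is $-1$, so
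\begin{equation}\label{alt}
\text{an imaginary root $a$ is compact if and only if $a+1$ is noncompact.}
\end{equation}

Regluing at $0$ by $w\in\wt W$, in a trivialization adapted to $T_\gamma$, gives a stratum $w\times\gamma$. It has $\theta_{w\times\gamma}=w\theta_\gamma w^{-1}$, and $w$ preserves the types of roots.

\subsection{Simple reflections}

Let $a$ be a simple affine root with reflection $s$. Let $\bP_a$ be the projective line of Iwahori structures which have the same parahoric structure of type $a$ as a given point $z\in\gamma$.

\begin{lemma}\label{fiber}
The strata meet $\bP_a$ as follows.
\begin{enumerate}
\item[(C$+$)] If $a$ is complex and $\sigma a>0$, then $\gamma$ meets $\bP_a$ in $z$. The complement lies in $s\times\gamma$, and $\ell(s\times\gamma)=\ell(\gamma)-2$.
\item[(C$-$)] If $a$ is complex and $\sigma a<0$, the roles of $\gamma$ and $s\times\gamma$ are reversed.
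\item[(c)] If $a$ is compact, then $\bP_a$ lies in $\gamma=s\times\gamma$.
\item[(n)] If $a$ is noncompact, then $\bP_a$ consists of a disc in $\gamma$ containing $z$, a disc in $s\times\gamma$ (which may equal $\gamma$), and a circle in a stratum $\gamma^a$. We have $\theta_{\gamma^a}=s\theta_\gamma$, and $\ell$ and $r$ both increase by one from $\gamma$ to $\gamma^a$.
\item[(r)] If $a$ is real, then $\gamma=s\times\gamma$ is the circle in a configuration of type {\rm(n)}.
\end{enumerate}
\end{lemma}

\begin{proof}
The intersections are the orbits of the real automorphisms of the parahoric structure. The complexified Lie algebra of this group is spanned by $\on{Lie}T_\gamma$ and those $e_b$ for which each of $b,\sigma b$ is positive or equal to $-a$. If $a$ is complex, exactly one $b=\pm a$ occurs, and the real element $ce_b+\sigma(ce_b)$ acts on $\bP_a$ as $ce_b$. Otherwise the group acts through an open subgroup of a real form of $PGL_2$. In that case the image of $T_\gamma$ is split if $a$ is real and compact if $a$ is imaginary. Passing from a disc to the circle changes the relative position of the flags at $0$ and $\infty$ by $s$.
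\end{proof}

For $F\in\cM$, define the normalized stalk $F_\gamma=F_z[\lfloor(\ell(\gamma)+r(\gamma))/2\rfloor]$. In each $\bP_a$, the shift is larger by one on the non-open stratum. Let $\cM^{\ge0}$ consist of the $F$ whose normalized stalks lie in degrees $\ge0$.

Let $S_\gamma$ be the extension by zero from $\gamma$ with normalized stalk $R_\gamma$. In a chart, costalks are computed from finitely many stalks using a triangulation. Hence the $S_\gamma$ are compact generators of $\cM$, and for compact $m$ the functor $\Hom(m,-)$ is uniformly bounded below on $\cM^{\ge0}$.

\begin{lemma}\label{rules}
\begin{enumerate}
\item Every $\Delta_w$ preserves $\cM^{\ge0}$.
\item The stalk $(\nabla_s*F)_\gamma$ is a finite extension of the following terms, where always $i\le1$:
$$\begin{array}{lll}
\text{case}&\text{straight term}&\text{other terms}\\ \hline
\rm(C-)&F_{s\times\gamma}&\\
\rm(C+)&F_{s\times\gamma}&F_\gamma[i]\\
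\rm(c)&F_{s\times\gamma}[1]&\\
\rm(n)&F_{s\times\gamma}[-1]&F_{\gamma^a}[i]\\
\rm(r)&&F_{\gamma'}[i],\ \gamma'\text{ meeting }\bP_a.
\end{array}$$
\item In case {\rm(C$-$)}, $\nabla_s*S_\gamma\simeq S_{s\times\gamma}$.
\item In case {\rm(r)}, restriction to $\gamma$ gives a map $\iota:\Delta_s*S_\gamma\to S_\gamma$. Its cone lives on the two discs, with normalized stalk $R_\gamma/(1-e^\alpha)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Lift $\bP_a\setminus z$ to $\Bun$ using the root subgroup. Then
$$(\Delta_s*F)_z=R\Gamma_c(\bP_a\setminus z,F)[1].$$
Filter by strata. A piece of $\bP_a\setminus z$ can have nonzero $H^0_c$ only if it is a point or a circle, and then $z$ lies in an open stratum. If $z$ lies in the non-open stratum, the open pieces are cells and have only $H^2_c$. This proves (1), and the same formula gives (3).

For (2), the triangle \eqref{kappa} adds only the terms $F_\gamma$ and $F_\gamma[1]$. Suppose $z$ lies in an open piece $j:O\to\bP_a$. Then the total contribution of $O$ is $R\Gamma(\bP_a\setminus z,j_!j^*F)[1]$. This vanishes if $O$ is a disc or a plane, and equals $F_z[1]$ if $O=\bP_a$.

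For (4), the stalk at a point of the circle is the compactly supported cohomology of a line. At a point of a disc it is the cohomology of the circle. Going once around the circle is rotation by $\pi$ in $SL_2(\R)$, which gives the class $\pm\alpha\in\Lambda^\tau$.
\end{proof}

\subsection{The Eisenstein sheaf}

Let $\gamma_0$ be the trivial bundle with the flag $B^\vee$. It has $\theta_{\gamma_0}=-\delta$. Put $S_0=S_{\gamma_0}$.

\begin{lemma}\label{eis}
\begin{enumerate}
\item For $w\in W$, the stalk $(\Delta_w*S_0)_{\gamma_0}$ is $R_{\gamma_0}$ if $w\in W^\delta$, and zero otherwise.
\item We have $\Hom(\Delta_{w_0}*S_0,F)\simeq F_{\gamma_0}$. The same holds for the longest element $w_L$ of a $\delta$-stable standard Levi subgroup, provided $F$ is built from the $\Delta_v*S_0$ with $v\in W_L$.
\item For $\lambda\in\Lambda^+$, we have $J_\lambda*S_0\simeq S_{t^\lambda\times\gamma_0}$. The underlying $G^\vee$-bundle of this stratum is trivial only if $\lambda\in(1-\delta)\Lambda$.
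\item Let $\lambda\in\Lambda$. Then $\Hom(J_\lambda*S_0,F)$ lies in degrees $\ge0$ for all $F\in\cM^{\ge0}$, and $J_\lambda*S_0\otimes_{R_{\gamma_0}}N\in\cM^{\ge0}$ for all $R_{\gamma_0}$-modules $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The real points of the Schubert cell of $w$ form $\R^{\ell(w)}$ if $w\in W^\delta$. Otherwise there are none.

(2) By adjunction, the left side is a shift of the sections of $F$ over the big cell in the flag variety of the Levi subgroup. A real cocharacter $\R_{>0}\to T^\vee(\R)$ contracts this cell to a real Borel subgroup, and $F$ is locally constant along its orbits. So the sections equal the stalk at that point. The shift is zero, as we see by taking $F=S_0$ and using (1).

(3) The element $t^\lambda$ acts on $\Lambda_\R$ as translation by $-\lambda$. Counting walls gives
\begin{equation}\label{len}
\ell(t^\lambda\times\gamma_0)=\ell(t^\lambda w_0\times\gamma_0)=\sum_{\alpha>0}|\langle\lambda+\delta\lambda,\alpha^\vee\rangle+1|.
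\end{equation}
If $\ell(w\times\gamma)=\ell(\gamma)+2\ell(w)$, then every step in a reduced word for $w$ has type (C$-$). By Lemma~\ref{rules}, in this case
\begin{equation}\label{asc}
\nabla_w*S_\gamma\simeq S_{w\times\gamma},\qquad(\nabla_{w^{-1}}*F)_\gamma\simeq F_{w\times\gamma}.
\end{equation}
Take $\mu$ such that $\mu$ and $\lambda+\mu$ are dominant. Then $J_\mu*S_{t^\lambda\times\gamma_0}$ and $J_{\lambda+\mu}*S_0$ both equal $S_{t^{\lambda+\mu}\times\gamma_0}$. This gives the first claim.

The bundle is induced from a $T^\vee$-bundle of degree $\pm(\lambda+\delta\lambda)$. Suppose it is trivial. Then $\delta\lambda=-\lambda$, so its $B^\vee$-reduction is a constant real Borel subgroup. These are all conjugate under $G^\vee(\R)$, so the $T^\vee$-bundle is trivial. Hence some loop $ct^\lambda$ with $c\in T^\vee$ is real, which means $c/\bar c=\lambda(-1)$. Write the unitary part of $c$ as $\exp(2\pi iv)$. Then $(1+\delta)v\in\lambda/2+\Lambda$, and applying $1-\delta$ gives $\lambda\in(1-\delta)\Lambda$.

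(4) Write $\lambda=\mu-\nu$ with $\mu,\nu$ regular dominant. We have $J_{-\nu}=\Delta_{t^{-\nu}w_0}*\Delta_{w_0}$. By (2), \eqref{len} and \eqref{asc},
$$\Hom(J_\lambda*S_0,F)\simeq(\Delta_{t^{-\mu}}*F)_{t^{-\nu}w_0\times\gamma_0},\qquad J_\lambda*S_0\simeq\Delta_{t^{-\nu}}*S_{t^\mu\times\gamma_0}.$$
Both claims now follow from Lemma~\ref{rules}(1).
\end{proof}

\begin{prop}\label{cyclic}
The object $S_0$ generates $\cM$ as an $\cH$-module.
\end{prop}

\begin{proof}
Say that $\gamma$ is reached if $S_\gamma$ lies in the submodule generated by $S_0$. This property is invariant under elements of length zero. By Lemmas~\ref{fiber} and \ref{rules}(3), it is invariant under crossing any wall which is not noncompact.

Suppose $\gamma$ has no imaginary roots. Then $\Lambda^\tau$ contains a regular element, so $T_\gamma$ defines a real reduction to $T^\vee$. Every real $T^\vee$-bundle is trivial over $\C^\times$. Indeed, this is clear for the factors $\R^\times$ and $\C^\times$, and for $U(1)$ it holds because $-1$ is the norm of $t$. So $\gamma\in\wt W\times\gamma_0$, and $\gamma$ is reached.

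Otherwise, by \eqref{alt} there are noncompact walls. Walking to the nearest one, we may assume that a simple root $a$ is noncompact. By descending induction on $r$, the stratum $\gamma^a$ is reached. By Lemma~\ref{rules}(4), the submodule contains the extension by zero from $\gamma$ of a finite $R_\gamma$-module of dimension $r(\gamma^a)-1=r(\gamma)$. A perfect complex with full support generates the derived category \cite{Ne}, so $\gamma$ is reached.
\end{proof}

\subsection{A uniform bound}

\begin{prop}\label{bound}
There is a constant $c$ such that $J_\lambda*\cM^{\ge0}\subset\cM^{\ge-c}$ for all $\lambda\in\Lambda$.
\end{prop}

\begin{proof}
By Lemma~\ref{rules}(1), it suffices to bound $\nabla_w$ uniformly in $w$. A generic segment from $\fa$ to $w\fa$ gives a reduced word for $w$, up to an element of length zero. The segment folds to a billiard path $p(t)$ in $\fa$ which meets only the interiors of walls. By Lemma~\ref{rules}(2), a stalk of $\nabla_w*F$ is built from shifted stalks of $F$, indexed by choosing one term of the table at each wall. Fix such a choice. Call a step a {\em break} if its term is not the straight one.

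Let $\theta(t)$ be the involution of the stratum reached at time $t$. Put
$$m(t)=p(t)-\theta(t)p(t),\qquad h(t)=\sum_{\beta>0}|\beta^\vee(m(t))|.$$
At a straight step $\theta$ becomes $s\theta s$. At a break it becomes $\theta$ or $s\theta=\theta s$. So $h$ is continuous. A run of straight steps unfolds to a segment with a fixed involution, so $h$ is convex along it. The slopes of $h$ lie in a set of at most $|W|^3$ elements, since they are determined by the direction of $p$, the linear part of $\theta$, and a chamber containing $m$.

We claim that the slope strictly increases at each break. Let $v,v'$ be the derivatives of $m$ before and after it, and let $a=\alpha^\vee+n$ be the wall. Put $\xi=\sum\on{sgn}(\beta^\vee(m))\beta^\vee$, summed over $\beta>0$ with $\beta^\vee(m)\ne0$. Then $\xi$ is $\tau$-invariant, because $\tau m=m$. The two slopes are
$$\xi(v)-\sum_{\beta^\vee(m)=0}|\beta^\vee(v)|\qquad\text{and}\qquad\xi(v')+\sum_{\beta^\vee(m)=0}|\beta^\vee(v')|.$$
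Note also that $\alpha^\vee(m)=(\sigma a)(p)$.

In case (C$+$) this number is positive, so $\xi(\alpha)>0$. Since $v'-v$ is a positive multiple of $\alpha+\tau\alpha$, we get $\xi(v')>\xi(v)$. In cases (n) and (r) we have $\alpha^\vee(m)=0$ and $v'-v\in\R\alpha$, so $\xi(v')=\xi(v)$. But $a$ is real on at least one side of the break, and on that side $\alpha^\vee$ is nonzero on the derivative. This proves the claim.

So there are at most $|W|^3$ breaks, and each contributes a shift of at most one. Along a run of straight steps, the shift is the number of compact walls minus the number of noncompact walls met by a segment. By \eqref{alt}, each family of parallel walls contributes at most one.
\end{proof}

\subsection{The square root of monodromy}

We write $V*F$ for the action of $V\in\Rep G$ through $\cH$.

\begin{prop}\label{root}
There are isomorphisms $g_V:V*F\to\eta^*V*F$, natural in $V$ and $F$ and multiplicative in $V$. They commute with the action of $\cH$, and $g_{\eta^*V}\circ g_V$ is the tautological automorphism of $V$.
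\end{prop}

\begin{proof}
For $x\in\C^\times$, modifications of a real bundle at $\{x,\sigma x\}$ are parametrized by the complex affine Grassmannian at $x$. So the Satake sheaves define Hecke functors $H_V$ on sheaves on $\Bun\times\C^\times$. They are monoidal in $V$ and commute with $\cH$. By the definition of $\eta$, we have $\sigma^*H_V\simeq H_{\eta^*V}\sigma^*$.

We show that $H_V(F)$ is locally constant along $\C^\times$, by the argument of Nadler and Yun \cite{NY}; compare \cite{C2}. A covector in the singular support of $F\in\cM$ is a real Higgs field $\phi$ with nilpotent residues at $0$ and $\infty$. Its invariant polynomials are constant, so $\phi$ is nilpotent everywhere.

Let $(\phi',\zeta)$ lie in the singular support of $H_V(F)$. By the estimates of \cite[\S5.4]{KS}, its pullback agrees with the pullback of some $(\phi,0)$ at a point of the smooth stack of modifications of some type $\mu$. Restricting to fixed $x$ shows that $\phi=\phi'$ away from $\{x,\sigma x\}$. Write the modification locally as $(t-x)^\mu$. Since both Higgs fields are regular at $x$, the value $\phi(x)$ lies in the parabolic subalgebra of $\mu$. Moving $x$ with the first bundle fixed shows that $\zeta$ is proportional to $\langle\phi(x),\mu\rangle$. This vanishes because $\phi(x)$ is nilpotent.

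Thus $H_V(F)$ is a local system on $\C^\times$ with values in $\cM$, and its fiber is its nearby cycles at $0$. Nearby cycles commute with smooth pullback, with proper pushforward, and with integration of monodromic sheaves along $T^\vee$. Hence they commute with convolution with $F$. So the fiber is Gaitsgory's central sheaf convolved with $F$, compatibly with monodromy and with the monoidal and central structures. By Theorem~\ref{DT}(2), it is $V*F$. Let $g_V$ be parallel transport along the half circle from $1$ to $\sigma(1)=-1$.
\end{proof}

\section{The Whittaker category}\label{s:whit}

The {\em Whittaker category} is the $\QC(\cG)$-module
$$\cC=\QC(X)\otimes_\cH\cM.$$
The functor $\Av:\cM\to\cC$, $m\mapsto\cO_X\otimes m$, has a continuous right adjoint with monad $\Xi*-$. This is because $X\to\cG$ is proper with trivial relative dualizing sheaf. By Theorem~\ref{DT}(4), for $h$ supported on $G^\vee$ we have
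\begin{equation}\label{av}
\Av(h*m)\simeq\VV(h)\otimes_R\Av(m).
\end{equation}
In particular $\Av(\Delta_w*m)\simeq\Av(m)$ for $w\in W$. For a finite simple reflection, $\Av$ turns the map $\kappa$ of \eqref{kappa} into $1-e^\alpha$ times an isomorphism.

Put $E_\lambda=\Av(J_\lambda*S_0)$. These compact objects generate $\cC$, by Proposition~\ref{cyclic} and because line bundles generate $\QC(X)$. By Lemmas~\ref{eis}(4) and \ref{rules}(1),
\begin{equation}\label{tor}
\Hom(J_\lambda*S_0,S_0)\text{ and }\Hom(E_\lambda,E_\mu)\text{ have Tor-amplitude}\ge0\text{ over }R_{\gamma_0}.
\end{equation}
Here $R_{\gamma_0}$ acts through the target. In particular these complexes are coconnective, with torsion-free $H^0$.

Our goal in this section is an equivalence $\cC\simeq\QC(Y)$.

\subsection{Spectral support of the Eisenstein sheaf}

\begin{prop}\label{Phi}
There is a $\QC(X)$-linear functor $\QC(\wt Y)\to\cM$ sending $\cO$ to $S_0$. It identifies $R_0$ with $R_{\gamma_0}=\End(S_0)$.
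\end{prop}

\begin{proof}
By \eqref{tor}, the internal endomorphism algebra of $S_0$ in $\QC(X)$ is coconnective, and its $H^0$ is a $B$-equivariant algebra $\cA_B$ which is torsion-free over $R_{\gamma_0}$. By Proposition~\ref{root}, the matrix coefficients of the $g_V$ define an equivariant homomorphism of $\cO(B)$-algebras
$$\cO(\{y\in G\eta\mid y^2\in B\})\to\cA_B.$$

We claim that it factors through $\cO(B\eta)$. By torsion-freeness we may invert any element of $R$ with nonzero image in $R_{\gamma_0}$, so we may assume that $y^2$ is regular semisimple. The scheme is then a disjoint union of pieces on which $y$ is $B$-conjugate into $T\dot w\eta$. On such a piece the functions $e^\lambda-e^{w\delta\lambda}\in R$ vanish. For $w\neq1$, one of them is nonzero in $R_{\gamma_0}$, since $\Lambda^\delta$ contains regular elements. This proves the claim.

A homomorphism to $H^0$ of a coconnective algebra is the same as a homomorphism to the algebra itself. Since $\wt Y\to X$ is affine, we obtain the functor. For $\lambda\in\Lambda^\delta$, the function $\lambda(y)$ has square $\lambda(y^2)$, which acts as $e^{2\lambda}$. So $\lambda(y)$ acts as $\pm e^\lambda$, and $R_0\to R_{\gamma_0}$ is bijective.
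\end{proof}

Composing with $\Av$ gives a $\QC(\cG)$-linear functor
$$\Phi:\QC(\wt Y)\to\cC,\qquad\cO(\lambda)\mapsto E_\lambda.$$
The internal endomorphism algebra of $E_0$ in $\QC(\cG)$ is coconnective. Let $\cA$ be its $H^0$. This is a $G$-equivariant algebra, torsion-free over $R_0$, and $\Phi$ gives a homomorphism $\cO_{Y'}\to\cA$. The image of $\cO_Y$ is central, since the $g_V$ are natural and commute with $\Xi$ and with $\Rep G$.

\subsection{Intertwining operators}

Put $\cE=\End(E_0)$. By Lemma~\ref{eis}(2),
\begin{equation}\label{E}
\Hom(E_0,\Av F)\simeq\Hom(\Delta_{w_0}*S_0,\Xi*F)\simeq(\Xi*F)_{\gamma_0}.
\end{equation}
By Lemma~\ref{eis}(1), $\cE$ therefore lies in degree zero, so $\cE=\cA^G$. It is filtered by free $R_0$-modules of rank one, indexed by $W^\delta$. On these pieces the two actions of $R$ differ by distinct elements of $W^\delta$.

Hence the centralizer of $R_0$ in $\cE$ is a finite $R_0$-algebra of rank one, and so equals $R_0$. Let $Q$ be the fraction field of $R_0$, and put $\cE_Q=Q\otimes_{R_0}\cE$. Since $\cO_Y$ is central, a unit of $\cE_Q$ which normalizes $R_0$ acts on $R_0$, and on $\cO_{Y'}$, by an element of $W^\delta$. That element is determined by its effect on the image of $R$.

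\begin{prop}\label{int}
There is a homomorphism $W^\delta\to\cE^\times$, $w\mapsto u_w$, such that $u_w$ acts on $\cO_{Y'}$ by $w$, and $1-u_s\in d_s\cE$ for every generator $s$.
\end{prop}

\begin{proof}
Fix $s=w_L$. Put $x=e^\alpha\in R_{\gamma_0}$ in type $A_1$, and $x=e^{\alpha+\delta\alpha}$ otherwise. We write $\sim$ for equality up to a unit of $R_0$.

\smallskip\noindent{\em Step 1: the standard operator.}
We construct a map $\iota_L:\Delta_s*S_0\to S_0$, and show that $A=\Av(\iota_L)\in\cE$ has the form $fu$. Here $u\in\cE_Q$ induces $s$, $u^2\in R_0^\times$, and $f$ is as follows:
$$\begin{array}{c|ccc}
&A_1&A_1\times A_1&A_2\\ \hline
f&1-x&1-x&(1-x)^2\\
\epsilon&1-x^2&(1-x)^2&(1-x)^2(1-x^2)\\
d=\epsilon/f&1+x&1-x&1-x^2
\end{array}$$
The second row is the image in $R_0$ of $\epsilon=\prod(1-e^\beta)\in R$, the product over the positive roots of $L$.

In type $A_1$, take the map $\iota$ of Lemma~\ref{rules}(4). Compare the two maps $\kappa$ and $(\nabla_s*\iota)\circ\iota$ from $\Delta_s*S_0$ to $\nabla_s*S_0$. Over $Q$ both objects become $S_0$, so the maps are proportional. Their ratio can be read off from the divisors of their cones on the stalk at $\gamma_0$. The first cone is $R_0/(1-x^2)$. The second has one copy of $R_0/(1-s(x))$ for each disc. Since $\Av(\kappa)\sim1-x^2$, we get $A^2\sim(1-s(x))^2$. As $A^2$ is $s$-invariant, this is $\sim(1-x)^2$.

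In type $A_1\times A_1$, both simple reflections of $L$ take $\gamma_0$ to the same stratum $\gamma$, the open orbit in $\bP^1\times\bP^1$. Take $\iota_L$ to be
$$\kappa:\Delta_s*S_0\simeq\Delta_{s_\alpha}*S_\gamma\to\nabla_{s_\alpha}*S_\gamma\simeq S_0.$$

In type $A_2$, put $\beta=\delta\alpha$ and $\gamma=s_\alpha\times\gamma_0$. Then $\beta^\vee$ is real for $\gamma$, and $e^\beta\in R_\gamma$ is the monodromy of $e^{-\alpha}$, so it corresponds to $x^{\pm1}$. Take $\iota_L$ to be
$$\Delta_{s_\alpha}*\Delta_{s_\beta}*S_\gamma\xrightarrow{\ \iota\ }\Delta_{s_\alpha}*S_\gamma\xrightarrow{\ \kappa\ }S_0.$$
The computation of type $A_1$ applies to the first arrow, and the second contributes another factor $1-x$.

\smallskip\noindent{\em Step 2: division.}
Let $\Xi_L$ be the quotient of $\Xi$ filtered by the $\Delta_v$, $v\in W_L$. By Lemma~\ref{eis}(1),(2), $\iota_L$ lifts to a map $\Delta_s*S_0\to\Xi_L*S_0$. After inverting $\epsilon$, the object $\Xi_L$ splits, and the lift has components only at $v=1$ and $v=s$.

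The module $\VV(\Xi_L)$ is the image of $\VV(\Xi)$ in the functions on the graphs of the elements of $W_L$. So the Demazure operator $(f_v)\mapsto\sum_vf_v/v(\epsilon)$ is an $R$-valued functional on it. Apply it to the lift, using \eqref{av}. We obtain an element
$$D=d^{-1}(u-c)\in\cE,\qquad c\in Q.$$
For any function $\varphi$ on $Y'$, we have
\begin{equation}\label{comm}
D\varphi-s(\varphi)D=-cd^{-1}(\varphi-s\varphi).
\end{equation}
Taking $\varphi\in R_0$ shows that $c$ is regular along every prime divisor not stable under $s$. Next, $D$ is integral over $R_0^s$, so its reduced norm in the quaternion algebra $Q\oplus Qu$ is regular. This gives $c\,s(c)\in u^2+dR_0$. Hence $c$ is also regular along the stable divisors, and it is a unit modulo $d$. Thus $u\in\cE^\times$.

We claim that $d\sim d_s$. By \eqref{ds}, only the sign in type $A_1$ is in question. If it were wrong, $Y'\to Y$ would be a $W^\delta$-torsor at the generic points of $\{d=0\}$. There the $\varphi-s\varphi$ generate the unit ideal. By \eqref{comm}, $c/d$ would lie in the localization of $\cA$, and hence in that of $\cE=\cA^G$. This is impossible, since $c/d$ has a pole.

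\smallskip\noindent{\em Step 3: normalization.}
The divisor $\{d_s=0\}$ is fixed pointwise by $s$. By \eqref{ds} it is a level set of a character $\beta_s$ with $s\beta_s=-\beta_s$ and $\langle\beta_s,\alpha^\vee\rangle=2$. So it has at most two components, each a translate of a subtorus. An $s$-invariant unit which equals $1$ on a component must equal $1$.

Units on a component extend to $R_0$, so we may rescale $u$ to make $c=1$ on the first component. Then $u^2\equiv c\,s(c)$ forces $u^2=1$. Hence $c=\pm1$ on the second component, if there is one. If the sign is negative, rescale again by a constant multiple of $e^{\beta_s/2}$. We obtain $u_s$ with $u_s^2=1$ and $1-u_s\in d_s\cE$.

Let $s\ne s'$, and let $n$ be the order of $ss'$. Then $\zeta=(u_su_{s'})^n$ is a unit of $R_0$ which is inverted by both $s$ and $s'$. So it is a scalar. Choose a maximal ideal $\mathfrak m\subset R_0$ containing $d_s$ and $d_{s'}$. The class of $1$ in the right module $\cE/\mathfrak m\cE$ is nonzero, and is fixed by $u_s$ and $u_{s'}$. So $\zeta=1$.
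\end{proof}

\begin{corollary}\label{Theta}
There is a $\QC(\cG)$-linear functor $\Theta:\QC(Y)\to\cC$ which preserves compact objects and satisfies $\Theta q_*\simeq\Phi\pi'^*$.
\end{corollary}

\begin{proof}
Generically over $\fc$, we have $\cB=\cO_{Y'}\rtimes W^\delta$, so the $u_w$ define a homomorphism $\cB\to\cA$ there. By Lemma~\ref{spec}(1) and torsion-freeness, it extends over $\fc$. By coconnectivity it gives a functor from $\cB$-modules to $\cC$ which sends $\cB$ to $E_0$. Compose this with the Morita equivalence between $\QC(Y)$ and $\cB$-modules. The functors $\Theta q_*$ and $\Phi\pi'^*$ are then given by the same homomorphism $\cO_{Y'}\to\cA$.
\end{proof}

\subsection{Descent}

\begin{prop}\label{descent}
The natural map $\Theta\pi_*\simeq\Phi\pi'^*\pi'_*\to\Phi$ is an isomorphism.
\end{prop}

\begin{proof}
Let $K$ be its cone. The functor $K$ preserves compact objects. It kills pullbacks from $Y$, since $\pi'^*$ is fully faithful. It also vanishes generically over $\fc$, where $\pi'$ is an isomorphism.

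We will base change to a localization or a completed local ring $k$ of $\cO(G)^G$. Let $\cC^\le$ be the closure of the $E_\lambda\otimes k$ under extensions, summands and the shift $[1]$. Define $\cC^\ge$ in the same way, using $[-1]$.

Let $I\subset k$ generate an ideal of height $j$ in the regular ring $R_0\otimes k$. The local cohomology of this ring along $I$ lies in degrees $\ge j$. By \eqref{tor}, the same holds for $R\Gamma_I\Hom(a,b)$ whenever $a\in\cC^\le$ and $b\in\cC^\ge$. Applying this to the identity of $a$ gives:
\begin{equation}\label{depth}
\text{if $a\in\cC^\le$, $a[-n]\in\cC^\ge$, and $a$ is supported in codimension $>n$, then $a=0$.}
\end{equation}

A vector bundle $E$ on $\wt Y_k$ has left and right resolutions by extensions of the $\cO(\lambda)$. Since $\wt Y_k$ has finite homological dimension, $E$ is a summand of a finite truncation of each. So $\Phi(E)\in\cC^\le\cap\cC^\ge$. The same holds for $\Theta(V)$ when $V$ is a vector bundle on $Y_k$, since $\Theta(V)$ is a summand of $\Phi(\pi^*V)$. Call $E$ {\em good} if $\pi_*E$ is a vector bundle. For good $E$ we conclude that
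\begin{equation}\label{good}
K(E)\in\cC^\le,\qquad K(E)[-1]\in\cC^\ge.
\end{equation}

First let $k$ be a local ring of $\cO(G)^G$ with $\dim R_0\otimes k\le1$, so that the fibers of $\pi$ have dimension at most one. We use the construction of \cite{VdB}. For dominant $\lambda$, choose a surjection from a vector bundle $V^\vee$ onto $R^1\pi_*\cO(-\lambda)$. It defines an extension
$$0\to\pi^*V\to E\to\cO(\lambda)\to0$$
with $R^1\pi_*E^\vee=0$. Since $R^1\pi_*\cO=0$, the bundle $E$ is relatively globally generated, and so $R^1\pi_*E=0$. By duality $E$ is good.

The kernel $E'$ of $\pi^*\pi_*E\to E$ is also good, because this surjection splits after applying $\pi_*$. Now $K(E')=K(E)[-1]$ lies in $\cC^\le\cap\cC^\ge$ by \eqref{good}. It vanishes by \eqref{depth} with $n=0$. So $K(\cO(\lambda))=0$ for dominant $\lambda$. These line bundles generate $\Perf(\wt Y)$ over $\Rep G$, so $K$ vanishes over $k$.

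Thus $K$ takes perfect complexes to objects supported in codimension at least two. Now let $k$ be the completion at a closed point. By \eqref{good} and \eqref{depth} with $n=1$, $K$ kills all good bundles. These generate, by Lemma~\ref{spec}(2). Hence $K=0$.
\end{proof}

\begin{thm}\label{whit}
The functor $\Theta:\QC(Y)\to\cC$ is an equivalence.
\end{thm}

\begin{proof}
By Proposition~\ref{descent}, its image contains the generators $E_\lambda=\Theta\pi_*\cO(\lambda)$. For full faithfulness, use $\Rep G$-linearity and Lemma~\ref{spec}(3). It then suffices to show that
$$R\Gamma(\wt Y,\cO(\lambda))\to\Hom(\Theta\cO,E_\lambda)$$
is an isomorphism for $\lambda\in\Lambda^+$. Note that $\Theta\cO$ is a summand of $E_0$.

If $\lambda\notin(1-\delta)\Lambda$, the source vanishes by Lemma~\ref{spec}(4). The target vanishes by \eqref{E} and Lemma~\ref{eis}(3), since $\Xi$ does not change the underlying bundle.

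Otherwise we may take $\lambda=0$. The target is a summand of $\cE$, so it lies in degree zero. Since $\cB$ is an Azumaya algebra over the central subalgebra $\cO_Y$, we have $\cA=\cA'\otimes_{\cO_Y}\cB$, where $\cA'$ is the centralizer of $\cB$. The target is therefore $(\cA'\otimes_{\cO_Y}\cO_{Y'})^G$. This is a subalgebra of $\cE$ which contains and centralizes $R_0$, so it equals $R_0$.
\end{proof}

\section{Sheaves on Langlands parameters}\label{s:main}

We have $\QC(\St)\simeq\QC(X)\otimes_{\QC(\cG)}\QC(X)$ by \cite{BFN}. So the natural functor $\Psi:\cH\to\QC(\St)$ and Theorem~\ref{whit} give an $\cH$-linear functor
$$\LL:\cM\to\QC(\St)\otimes_\cH\cM\simeq\QC(X)\otimes_{\QC(\cG)}\cC\simeq\QC(Z).$$
By the self-duality of $\QC(X)$ over $\QC(\cG)$, the object $\LL(m)$ is the kernel of the functor $E\mapsto\Av(E*m)$. For $m=S_0$, Propositions~\ref{Phi} and \ref{descent} identify this functor with pull and push along $X\leftarrow\wt Y\to Y$. Therefore
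\begin{equation}\label{LS}
\LL(S_0)\simeq\cO_{\wt Y}.
\end{equation}

\subsection{Full faithfulness}

\begin{prop}\label{ff}
The functor $\LL$ is fully faithful on compact objects.
\end{prop}

\begin{proof}
The functor $\Psi$ has a fully faithful left adjoint $\Upsilon$, which is $\cH$-bilinear by rigidity. Let $m,m'$ be compact, with internal Hom $h\in\cH$. The map on Hom complexes induced by $\LL$ is
$$\Hom(\one,h)\to\Hom(\Upsilon\Psi\one,h).$$
The cone of $\Upsilon\Psi\one\to\one$ is killed by $\Psi$, so it is infinitely connective for the standard t-structure on $\IC(\St)$. It is therefore enough to show that $h$ is bounded below.

Let $P\in\Coh(\St)$, with convolution dual $P^\vee$. Then
$$\Hom(J_\lambda*P*J_\mu,h)=\Hom(m,J_{-\mu}*P^\vee*J_{-\lambda}*m').$$
The object $P^\vee$ is built from finitely many $\Delta_w$, and $m'$ from finitely many $S_\gamma$. By Proposition~\ref{bound}, this complex is bounded below uniformly in $\lambda,\mu$. The line bundles $\cO(\lambda)\boxtimes\cO(\mu)$ generate $\QC(\St)^{\le0}$ under extensions and colimits. So the quasi-coherent complex $\mathcal Hom(P,h)$ is bounded below.

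We now show by noetherian induction that $i^!h$ is bounded below for every reduced closed substack $i:V\to\St$. On the smooth locus of $V$, ind-coherent and quasi-coherent sheaves agree, and $i^!h$ is $\mathcal Hom(\cO_V,h)$. The part of $i^!h$ supported on the singular locus is bounded below by induction, since every coherent sheaf supported there is a finite extension of sheaves on the reduced singular locus. The same d\'evissage passes from $\St_{\rm red}$ to $\St$.
\end{proof}

\subsection{Generation}\label{s:gen}

A point of $Z$ is a pair $(y,B_1)$ with $y\in G\eta$ and $y^2\in B_1$. Let $Z_w$ be the reduced locus where $B_1$ and ${}^yB_1$ have relative position $w$. It is empty unless $\delta(w)=w^{-1}$. In that case the elements exchanging $B$ and ${}^wB$ form a torsor under $B\cap{}^wB$, and $Z_w$ is its quotient by conjugation. So $Z_w$ is smooth of dimension zero, and its coherent sheaves are generated by the $\cO(\lambda)$. Since $Z$ is quasi-smooth of virtual dimension zero, it is underived. Note that $Z_1=\wt Y$.

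\begin{prop}\label{gen}
The object $\cO_{\wt Y}$ generates $\Coh(Z)$ under the action of $\Coh(\St)$.
\end{prop}

\begin{proof}
We show by induction on $n$ that it generates all objects supported on $Z_{\le n}=\bigcup_{\ell(w)\le n}Z_w$. Let $\ell(w)=n>0$ and $\delta(w)=w^{-1}$. It suffices to produce an object supported on $Z_{\le n}$ whose restriction to $Z\setminus Z_{\le n-1}$ has $\cO_{Z_w}$ as a summand.

Choose a simple reflection $s$ with $sw<w$, with minimal parabolic $P$. Let $w'$ be the shortest element of $\langle s\rangle w\langle\delta s\rangle$. Convolve $\cO_{\overline{Z}_{w'}}$ with the structure sheaf of $X\times_{P/P}X$. The result is supported on $\bigcup_{v\le w}Z_v$. Away from $Z_{\le n-1}$, it is the direct image of $\cO_\Gamma$. Here $\Gamma$ is the derived stack of triples $(y,B_1,B_2)$ with $(y,B_1)\in Z_{w'}$, $y^2\in B_2$, the Borel $B_2$ in the line $\bP$ of type $s$ through $B_1$, and $(B_2,{}^yB_2)$ in position $w$. It is cut out by the single equation saying that $y^2$ fixes the point $z=B_2$ of $\bP\setminus B_1\simeq\mathbf A^1$.

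Suppose $sw\ne w\delta(s)$. Multiplying $y$ by the root subgroup of $s$ changes the action of $y^2$ on $\mathbf A^1$ by an arbitrary translation, so the equation is smooth. Given $(y,B_2)\in Z_w$, there is exactly one choice of $B_1$, namely the point of $\bP$ closest to ${}^y\bP$.

Suppose $sw=w\delta(s)$. Then projection identifies ${}^y\bP$ with $\bP$, and $y$ acts on $\mathbf A^1$ by $z\mapsto az+b$. We require $z$ to be fixed by $y^2$ but not by $y$. So the equation is $a=-1$, which is smooth. Given $(y,B_2)\in Z_w$, the element $y$ acts on $\bP$ as an involution, and $B_1$ is one of its two fixed points.

In both cases $\Gamma$ is smooth, and it is finite and surjective over $Z_w$. The trace splits $\cO_{Z_w}$ off its direct image.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Proposition~\ref{cyclic}, $S_0$ generates the compact objects of $\cM$ under the action of $\Coh(\St)$. By \eqref{LS} and Propositions~\ref{ff} and \ref{gen}, $\LL$ restricts to a $\Coh(\St)$-linear equivalence from these compact objects onto $\Coh(Z)$. Pass to ind-completions.
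\end{proof}

\subsection{Application to real groups}

\begin{proof}[Proof of Corollary~\ref{cor}]
The equivalence is linear over $R=\End(\one)$. This ring acts on $\cM$ by monodromy, and on $\IC(Z)$ through the ordered eigenvalues of $g\eta(g)$. Restricting to the objects supported at $t\in\Spec R$ gives (1).

A semistable bundle on the twistor line has no deformations. It therefore defines an open substack $G_\R\backslash G^\vee/N^\vee\subset\Bun$. Extension by zero from this substack is fully faithful and preserves compact objects. It commutes with the finite Hecke category, which does not change the underlying bundle. Composing it with Theorem~\ref{main} gives (2).
\end{proof}

\end{document}
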